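\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}

\title[Subgroups of exponential index]{Subgroups of exponential index\\ in the mapping class group\\ of a closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a constant and let $F$ be a closed surface, orientable or not, of sufficiently large genus $g$. We show that a subgroup of the mapping class group of $F$ of index at most $C^g$ preserves a regular cover of the unit tangent bundle of $F$ whose degree is bounded in terms of $C$. It also contains the commutator subgroup of the group generated by the twists about the non-separating curves that lift to this cover. We deduce that every maximal subgroup of index at most $C^g$ is a congruence subgroup and, unless it is the twist subgroup, is the stabiliser of such a cover.
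\end{abstract}

\maketitle

\section{Introduction}

Lanier and Margalit \cite{LM} determined the normal closures of the periodic elements of the mapping class group of a closed orientable surface $S_g$. Le\'sniak \cite{Le} then decided which periodic mapping classes of a closed non-orientable surface $N_g$ have a normal closure containing the commutator subgroup, and read her result as a restriction on the regular covers of moduli space. Behind such restrictions is the question of what the covers are, that is, what the subgroups of finite index are. In this paper we answer it for the maximal subgroups whose index is at most exponential in the genus, and we prove a structure theorem for all subgroups of that size.

Let $F$ be $N_g$ or $S_g$ and let $\M(F)$ be its mapping class group, where for $S_g$ we take only the orientation-preserving classes. A subgroup of $\M(F)$ is a \emph{congruence subgroup} if it contains the kernel of $\M(F)\to\Out(\pi_1(F)/\Lambda)$ for some characteristic subgroup $\Lambda$ of finite index in $\pi_1(F)$. The congruence subgroup problem \cite{Iv} asks whether every subgroup of finite index is of this kind. For orientable surfaces the answer is positive in genus at most $2$, punctures being allowed \cite{DDH,As,Bog}. To our knowledge it is unknown in higher genus.

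In high genus only the very smallest indices have been understood. Berrick, Gebhardt and Paris \cite{BGP} proved that for $g\geq3$ the proper subgroups of $\M(S_g)$ of index at most $2^{g-1}(2^g+1)$ are the stabilisers of spin structures. Szepietowski \cite{Sz} obtained the analogous classification for $\M(N_g)$, up to an index of order $2^g$. Kielak and Pierro \cite{KP} showed that the smallest non-trivial quotient of $\M(S_g)$ is $\mathrm{Sp}_{2g}(\Z_2)$. Beyond these bounds there are many subgroups of exponential index. For instance, $\M(S_g)$ acts on the covers of $S_g$ with a given finite simple deck group, and Dunfield and Thurston \cite{DT} obtained alternating quotients in this way. Higher spin structures give further examples.

All these examples come from covers of the unit tangent bundle $UF$, and we need some notation for them. Let $\pi_1^+(UF)$ be the subgroup of $\pi_1(UF)$ consisting of the loops whose projections preserve the orientation of $F$. It is the whole group for $S_g$ and has index $2$ for $N_g$. Through the derivative, $\M(F)$ acts on the normal subgroups of $\pi_1(UF)$, and we write $\M(F,K)$ for the stabiliser of a normal subgroup $K$. A two-sided simple closed curve $c$ \emph{lifts to $K$} if the loop $\tilde c$ formed by its unit tangent vectors lies in $K$. Let $\T(F,K)\subseteq\M(F,K)$ be the group generated by the Dehn twists about the non-separating two-sided curves that lift to $K$. Finally, let $\T(F)$ be the \emph{twist subgroup}, generated by all Dehn twists. It equals $\M(S_g)$ in the orientable case and has index $2$ in $\M(N_g)$.

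Our main results are the following.

\begin{thm}\label{main}
For every $C>1$ there is $g_0$ with the following property. Let $g\geq g_0$, let $F$ be $N_g$ or $S_g$, and let $H$ be a subgroup of $\M(F)$ of index at most $C^g$. Then there is a normal subgroup $K$ of $\pi_1(UF)$, contained in $\pi_1^+(UF)$, such that
\begin{enumerate}
\item $[\T(F,K),\T(F,K)]\subseteq H\subseteq\M(F,K)$;
\item the index of $K$ in $\pi_1^+(UF)$ is at most $C$ if $F=N_g$, and at most $\sqrt C$ if $F=S_g$;
\item $\M(F,K)\neq\M(F)$, unless $H$ contains $\T(F)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{maximal}
Let $C$, $g$ and $F$ be as in Theorem \ref{main}. Every maximal subgroup of $\M(F)$ of index at most $C^g$ is a congruence subgroup. It is either $\T(N_g)$ or the stabiliser $\M(F,K)$ of a subgroup $K$ satisfying the bound in Theorem \ref{main}(2).
\end{thm}

\begin{rem}\label{converse}
Conversely, suppose that $K$ has index $q$ in $\pi_1^+(UF)$. The group $\pi_1(US_g)$ has $2g+1$ generators, and $\pi_1(UN_g)$ is generated by the fibre and $g$ orientation-reversing loops. Counting homomorphisms onto $\pi_1(UF)/K$ shows that $\M(F,K)$ has index at most $q^{2g+1}$ for $S_g$ and at most $q^{g+1}$ for $N_g$. So the bounds in (2) are the natural ones.
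\end{rem}

\begin{cor}\label{simple}
Let $C$, $g$ and $F$ be as in Theorem \ref{main}. No proper subgroup of $\M(F)$ of index at most $C^g$ maps onto every congruence quotient. If a finite simple quotient of $\M(F)$ has a proper subgroup of index at most $C^g$, then it is a congruence quotient.
\end{cor}

\begin{cor}\label{gaps}
For infinitely many $g$ let $H_g$ be a maximal subgroup of $\M(N_g)$ (respectively $\M(S_g)$), and suppose that the $g$-th root of its index has a finite limit. Then the limit is an integer (respectively a perfect square). For large $g$, every maximal subgroup of $\M(S_g)$ of index at most $8^g$ is the stabiliser of a spin structure or of a non-zero class in $H^1(S_g;\Z_2)$.
\end{cor}

\begin{rem}
We do not prove that every subgroup of index at most $C^g$ is a congruence subgroup. Theorem \ref{main} reduces this question to the subgroups lying between the two groups in (1). We also make no attempt to estimate $g_0$.
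\end{rem}

In terms of moduli spaces of Klein or Riemann surfaces, Theorem \ref{main} concerns the connected orbifold covers of degree at most $C^g$. Apart from the trivial cover and the double cover given by $\T(N_g)$, each of them factors through a non-trivial cover that parametrises surfaces equipped with a cover of bounded degree of the unit tangent bundle.

The proof uses several ideas of others. Elements with small support are produced by a commutator argument modelled on Bochert's bound for the index of a primitive permutation group \cite{Boc}. They are assembled by means of the generating sets for framed mapping class groups of Calderon and Salter \cite{CS}. The idea of reading off a cover from the action of a pushing subgroup goes back to \cite{DDH,As}. The last step is the criterion of \cite{LM,Le} for a normal subgroup to contain the twist subgroup.

The paper is arranged as follows. Section \ref{sec:prem} collects facts about twists, framings and pushes. In Section \ref{sec:good} we consider an action of $\M(F)$ on at most $C^g$ points and find large subsurfaces that act almost trivially on a given point. In Section \ref{sec:join} we show that two such subsurfaces can be joined along any arc. In Section \ref{sec:cover} we use them to attach a cover of $UF$ to each point. The results stated above are proved in Section \ref{sec:max}.

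\section{Preliminaries}\label{sec:prem}

\subsection{Curves and twists}
A \emph{curve} is a simple closed curve. We write $S_h^n$ for the orientable surface of genus $h$ with $n$ boundary components. For a compact subsurface $V\subset F$, the group $\M(V)$ consists of the mapping classes fixing $\partial V$ pointwise. It maps to $\M(F)$, and so acts on every $\M(F)$-set. Whenever we work in an orientable subsurface, we orient it and take all twists to be right-handed. If $a$ and $b$ meet once, then $T_aT_bT_a=T_bT_aT_b$ and $T_a(b)=T_b^{-1}(a)$. A \emph{chain} is a sequence of curves in which consecutive curves meet once and all other pairs are disjoint.

The next lemma is proved in \cite[Section 2]{LM} for $S_g$. For $N_g$ it combines \cite[Lemma 3.1]{Le} with Korkmaz's description of the commutator subgroup \cite{Ko}.

\begin{lem}\label{pair}
Let $g\geq7$ and let $c$, $d$ be two-sided curves meeting once. The normal closure of $T_c^{-1}T_d$ in $\M(F)$ is $\T(F)$.
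\end{lem}

\begin{lem}\label{connected}
Let $g\geq20$ and $1\leq k\leq g/10$. Any two subsurfaces of $F$ homeomorphic to $S_k^1$ are joined, up to isotopy, by a sequence of such subsurfaces in which consecutive terms are disjoint.
\end{lem}

\begin{proof}
We use Putman's method \cite{Pu}. The group $\M(F)$ is generated by the twists about a chain $a_1,a_2,\dots$ of at least $g-1$ curves, one further twist and, for $N_g$, a crosscap slide. The supports of the last two miss $a_j$ for $j\geq5$; see \cite[Section 4.4]{FM} and \cite{St}. Let $W_1$ and $W_2$ be regular neighbourhoods of $a_6\cup\dots\cup a_{2k+5}$ and $a_{2k+8}\cup\dots\cup a_{4k+7}$. They are disjoint copies of $S_k^1$, and each generator fixes one of them. The set of subsurfaces that can be joined to $W_1$ is therefore invariant under $\M(F)$. Since $\M(F)$ is transitive on the copies of $S_k^1$, the lemma follows.
\end{proof}

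\subsection{Framings}
A \emph{framed subsurface} is a compact connected orientable subsurface $R\subset F$ with non-empty boundary, together with a unit vector field $\xi\colon R\to UF$. Once $R$ is oriented, each oriented curve in $R$ has a winding number with respect to $\xi$. The winding numbers of curves forming a basis of $H_1(R;\Z)$ can be prescribed freely, and they determine $\xi$ up to homotopy. A curve $c$ is \emph{admissible} if it is non-separating in $R$ and has winding number $0$. In that case $\tilde c$ is homotopic to $\xi(c)$. Let $\M(R,\xi)$ be the subgroup of $\M(R)$ preserving $\xi$ up to homotopy relative to $\partial R$. This group and the set of admissible curves depend only on the homotopy class of $\xi$, and not on the orientation of $R$.

We will often use the following elementary fact (see \cite[Section 2]{CS}).
\begin{enumerate}
\item[(W)] A framed surface of genus at least $2$ contains non-separating curves of every winding number. Any two points of its boundary are joined by non-separating arcs of every winding number.
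\end{enumerate}
For example, applying (W) to one curve after another gives a chain of four admissible curves in any framed surface of genus $5$.

A collection of curves is \emph{$E$-arboreal} if any two of them meet at most once and the intersection graph is a tree containing the Dynkin diagram $E_6$ as a full subgraph. The following theorem is due to Calderon and Salter \cite[Theorem B and Sections 2 and 5]{CS}. Part (c) is the inductive step by which they build the generating sets called assemblages.

\begin{thm}\label{framed}
Let $(R,\xi)$ be a framed surface of genus at least $5$.
\begin{enumerate}[(a)]
\item $\M(R,\xi)$ is generated by the twists about admissible curves. It is transitive on the oriented non-separating curves of any given winding number.
\item If $R$ is a regular neighbourhood of an $E$-arboreal collection of admissible curves, then the twists about these curves generate $\M(R,\xi)$.
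\item Suppose that $R$ is a regular neighbourhood of $Q\cup c$, where $Q$ is a subsurface of genus at least $5$ and $c$ is an admissible curve meeting $Q$ in a single essential arc. Then $\M(R,\xi)$ is generated by $\M(Q,\xi)$ and $T_c$.
\end{enumerate}
\end{thm}

\subsection{Pushing a disc}
Let $b$ be a non-separating two-sided curve with a chosen side. Cut $F$ along $b$ and glue a disc $D$ to the new boundary component belonging to the chosen side. We call the result $F_b$, and define $V_b$ in the same way for a subsurface $V$ containing $b$. Dragging $D$ along a loop and then regluing the cut gives a homomorphism
\[
\Push\colon\pi_1^+(UF_b)\to\M(F),
\]
where the base vector lies over $D$ (see \cite[Section 4.2]{FM}). We need two of its properties.

\begin{enumerate}
\item[(P1)] Let $A\subset F_b$ be an annulus with $D$ in its interior and with boundary curves $c$, $c'$. Turning $A$ once around shows that $\Push$ sends the tangent lift of the core of $A$ to $(T_c^{-1}T_{c'})^{\pm1}$. If $A$ is a neighbourhood of $D\cup\delta\cup c$, where $\delta$ is an arc from $D$ to $c$, then $c'$ is the band sum of $c$ and $b$ along $\delta$.
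\item[(P2)] Let $\rho\colon\pi_1(UF)\to G$ be a homomorphism whose restriction to $\pi_1(U(F\setminus b))$ factors through $\pi_1(UF_b)$, and let $t$ be a loop crossing $b$ once. Compose $\rho$ with the push along a loop $\gamma$ avoiding the base point. The push is isotopic to the identity in $F_b$, so the restriction of $\rho$ does not change. The part of $t$ leading to $D$ is dragged along $\gamma$, so $\rho(t)$ is multiplied by $\rho(\gamma)^{\pm1}$, where $\gamma$ is joined to the base point along that part of $t$.
\end{enumerate}

\section{Good subsurfaces}\label{sec:good}

From now on $X$ is a set of at most $C^g$ points on which $\M(F)$ acts. By ``$g$ is large'' we mean that $g$ exceeds a bound depending only on $C$ and on the other constants already fixed. The bound never depends on $X$.

\begin{lem}\label{cyclic}
Suppose that some elements of $\M(F)$ all send $x\in X$ to the same point, and that the graph joining two of them when they commute is connected. Then they have the same orbit through $x$ and induce the same permutation of it.
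\end{lem}

\begin{proof}
If $s$ and $t$ commute and $sx=tx$, then $s(t^nx)=t^nsx=t(t^nx)$ for all $n$. So the conclusion holds along each edge of the graph.
\end{proof}

\begin{defi}
A framed subsurface $(R,\xi)$ of genus at least $5$ is \emph{good at} $x\in X$ if $\M(R,\xi)$ acts on the orbit $\M(R,\xi)x$ through an abelian group.
\end{defi}

By Theorem \ref{framed}(a), all admissible twists in a good subsurface induce the same permutation of this orbit, and every element of $\M(R,\xi)$ acts on it as a power of that permutation. Subsurfaces of $R$ of genus at least $5$, with the restricted framing, are good as well. If $R$ is good at $x$, then $\phi(R)$ is good at $\phi x$. In particular, $R$ is good at $\phi x$ whenever $\phi$ is supported outside $R$.

\begin{lem}\label{extend}
Let $Q$ be good at $x$. Let $c$ be a curve meeting $Q$ in a single non-separating arc, and suppose that a regular neighbourhood $R$ of $Q\cup c$ is orientable. Extend the framing to $R$ so that $c$ is admissible. If $T_cx=T_ex$ for an admissible curve $e\subset Q$, then $R$ is good at $x$.
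\end{lem}

\begin{proof}
By (W) we may take $e$ disjoint from $c$. By Lemma \ref{cyclic}, $T_c$ acts on $\M(Q,\xi)x=\langle T_e\rangle x$ as $T_e$ does. Now apply Theorem \ref{framed}(c).
\end{proof}

\begin{prop}\label{exist}
Let $\eta>0$ and $k=\lfloor\eta g\rfloor$. There is $\varepsilon>0$, depending only on $C$ and $\eta$, such that the following holds for large $g$. For every $x\in X$, every subsurface $W\cong S_k^1$ of $F$ contains a framed subsurface which is good at $x$, has one boundary component and has genus at least $\varepsilon g$.
\end{prop}

\begin{proof}
\textbf{Step 1:} five subsurfaces sharing a band. For $n<k$ let $u(n)$ be the mean of $\log|\M(S)y|$ over $y\in\M(W)x$, where $S\subset W$ is a copy of $S_n^1$. The mean does not depend on the copy, because $\M(W)$ permutes the copies transitively. The function $u$ is non-decreasing with values in $[0,g\log C]$. Hence there is $n$ with $k/20\leq n\leq k/10$ and
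\[
u(n+1)-u(n)\leq\frac{22}{\eta}\log C.
\]

Take a rectangle $\Delta$ and five copies $A_1,\dots,A_5$ of $S_n^2$. Glue each $A_i$ to $\Delta$, orientably, along two intervals: one joins the first boundary component of $A_i$ to the top of $\Delta$, and the other joins the second to the bottom. From left to right, put the intervals in the order $2,1,4,3,5$ on the top and $1,3,2,5,4$ on the bottom. Let $\sigma_i$ be a straight segment in $\Delta$ joining the two intervals of $A_i$. Then $\sigma_i$ and $\sigma_j$ cross exactly when $|i-j|=1$. The resulting surface has genus $5n+O(1)$ and boundedly many boundary components, so we can embed it in $W$. Put $B_i=A_i\cup\Delta\cong S_{n+1}^1$. For $i\neq j$ the groups $\M(A_i)$ and $\M(B_j)$ commute in $\M(F)$.

Since $A_i$ contains a copy of $S_n^1$, the non-negative quantity $\log(|\M(B_i)y|/|\M(A_i)y|)$ has mean at most $u(n+1)-u(n)$. So for some $y\in\M(W)x$ the sum of these five quantities is at most $\log d$, where $d=C^{110/\eta}$. After moving the whole configuration by an element of $\M(W)$ we may assume that $y=x$. Thus
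\[
|\M(B_i)x|\leq d\,|\M(A_i)x|\qquad(i=1,\dots,5).
\]

\textbf{Step 2:} many curves through the band. Fix $i$ and drop it from the notation. Let $m=2n$. Choose a chain $e_1,\dots,e_m$ in $B$ with $e_1\cap\Delta=\sigma$ and $e_2,\dots,e_m\subset A$. For $0\leq s<t\leq m$ put
\[
c_{st}=T_{e_{s+1}}T_{e_{s+2}}\cdots T_{e_{t-1}}(e_t),\qquad T_{st}=T_{c_{st}}.
\]
The twists $T_{st}$ are the images of the usual band generators of the braid group. The curves $c_{st}$ with $s\geq1$ lie in $A$, and the curves $c_{0t}$ lie in the $\M(A)$-orbit of $e_1$. For $1\leq s<t$ we have $T_{0s}(c_{st})=c_{0t}$, and therefore
\begin{equation}\label{band}
T_{0s}^{-1}T_{0t}=T_{st}T_{0s}^{-1}.
\end{equation}
For $1\leq s_1<s_2<\cdots$ the curves $c_{0s_1},c_{s_1s_2},c_{s_2s_3},\dots$ form a chain.

Let $\mu$ be the uniform probability measure on $\M(B)x$. Put $O=\M(A)x$ and $\theta=\mu(O)\geq1/d$. The number $\kappa=\mu(O\cap T_{0s}O)$ does not depend on $s$, and \eqref{band} gives $\mu(T_{0s}O\cap T_{0t}O)=\kappa$ for $s\neq t$. We apply the Cauchy--Schwarz inequality to the sum of the indicator functions of the sets $T_{0s}O$ and get
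\[
m^2\theta^2\leq m\theta+m^2\kappa.
\]
Hence $\kappa/\theta\geq\theta-1/m\geq1/(2d)$ for large $g$. For each $s$, the ratio $\kappa/\theta$ is the proportion of $y\in O$ with $T_{0s}^{-1}y\in O$. So some $y\in O$ has this property for at least $n/d$ values of $s$. Moving the chain by an element of $\M(A)$, we may assume that $y=x$. We obtain a set $J$ of at least $n/d$ indices such that for each $s\in J$ there is $p\in\M(A)$ with $T_{0s}\,p\,x=x$. Let us call the curves $c_{0s}$ with $s\in J$ the \emph{selected} curves of $B$.

\textbf{Step 3:} a commutator. Let $a\subset B_i$ and $b\subset B_j$ be selected curves, where $|i-j|=1$. They meet once. There are $p\in\M(A_i)$ and $q\in\M(A_j)$ such that $T_ap$ and $T_bq$ fix $x$. Since $p$ commutes with $T_b$ and $q$, and $q$ commutes with $T_a$, we have
\[
(T_ap)(T_bq)(T_ap)^{-1}(T_bq)^{-1}=T_aT_bT_a^{-1}T_b^{-1}=T_b^{-1}T_a.
\]
Thus $T_ax=T_bx$. It follows that the twists about all selected curves send $x$ to the same point. Selected curves of $B_i$ and $B_j$ are disjoint when $|i-j|\geq2$, so Lemma \ref{cyclic} applies. Hence the group $\Phi$ generated by these twists acts on $\Phi x$ through a cyclic group.

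Choose one selected curve $a_i\subset B_i$ for each $i\neq3$. Let $s_1<\dots<s_r$ be the indices selected in $B_3$ and put $a_3=c_{0s_1}$. The curves $a_1,\dots,a_5$ form a chain, and the chain $c_{s_1s_2},\dots,c_{s_{r-1}s_r}$ in $A_3$ is attached to it at $a_3$. Together they form an $E$-arboreal collection, and by \eqref{band} all their twists lie in $\Phi$. Frame a regular neighbourhood of the collection so that all its curves are admissible. Its genus is at least $(r-1)/2$, where $r\geq k/(20d)$, and it is good at $x$ by Theorem \ref{framed}(b). It contains a subsurface of the same genus with one boundary component. So we may take $\varepsilon=\eta/(50d)$.
\end{proof}

\section{Joining good subsurfaces}\label{sec:join}

In the next proposition the band is arbitrary. In particular, it need not respect any given orientations of the two subsurfaces.

\begin{prop}\label{join}
Let $\lambda>0$ and let $g$ be large. Let $R_1$ and $R_2$ be disjoint framed subsurfaces of genus at least $\lambda g$, both good at $x$. Let $R$ be obtained by joining them with a band in their complement, and let $\xi$ be a framing of $R$ extending the given ones. Then $(R,\xi)$ is good at $x$.
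\end{prop}

\begin{proof}
\textbf{Step 1:} a piece with a large orbit. Let $m=\lfloor\lambda g/10\rfloor$. We choose the following pairwise disjoint subsurfaces, each with one boundary component:
\begin{itemize}
\item $P_1',\dots,P_m'\subset R_1$, of genus $5$;
\item $P_1'',\dots,P_m''\subset R_2$, each a regular neighbourhood of a chain of four admissible curves;
\item $Q_0,\dots,Q_m\subset R_1$, of genus $2$.
\end{itemize}
Pick an admissible curve $c_j$ in each $Q_j$ and put $e=c_0$. Join $P_j'$ to $P_j''$ by a thin band running once through the band of $R$, and call the result $P_j$. We can do this so that the $P_j$ are disjoint from one another and from the $Q_i$.

For $1\leq j\leq m+1$ let $V_j$ be obtained from $R$ by removing the interiors of $Q_0$ and of the $P_i$, $Q_i$ with $1\leq i<j$. These surfaces are connected, nested and of genus at least $\lambda g$. Since $|X|\leq C^g$, there is $j\leq m$ with
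\[
|\M(V_j)x|\leq d\,|\M(V_{j+1})x|,\qquad d=C^{11/\lambda}.
\]
We write $V$, $P$, $P'$, $P''$, $c$ for the objects with this index. Let $a_1,\dots,a_4$ be the chain in $P''$.

\textbf{Step 2:} a curve along the band. Let $w$ be a properly embedded arc in $P$ which crosses $P'$ in a non-separating arc, runs along the thin band, and then crosses $P''$, meeting $a_1$ once and missing $a_2,a_3,a_4$. We claim that there is a curve $f\subset V$ with
\begin{equation}\label{f}
f\cap P=w\qquad\text{and}\qquad T_fx=T_ex.
\end{equation}

Let $\mu$ be the uniform probability measure on $Y=\M(V)x$. For a curve $a\subset V$ put
\[
E_a=\{y\in Y: T_ay=T_ey\}.
\]
The group $\M(V)$ commutes with $T_e$, so $\phi E_a=E_{\phi(a)}$ for $\phi\in\M(V)$. Let $V'$ be the closure of $V\setminus P$ and put $O=\M(V')x$. We have $x\in E_c$ because $R_1$ is good. Hence $O\cap E_c$ contains $\M(V_{j+1})x$, and $\mu(O\cap E_c)\geq1/d$.

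Fix an integer $l>2d^2$. For large $g$ the surface $V'$ has large genus, so we can find disjoint curves $b_1,\dots,b_l,f_1,\dots,f_l$ in $V$ such that
\begin{itemize}
\item each $b_s$ lies in $V'$ and each $f_s$ meets $P$ in a parallel copy of $w$;
\item the complement of all these curves in $V'$ is connected.
\end{itemize}
Their complement in $V$ is then connected too. All the $b_s$ lie in the $\M(V')$-orbit of $c$, and up to isotopy all the $f_s$ lie in a single $\M(V')$-orbit. Since $O$ is invariant under $\M(V')$, we get
\[
\mu(O\cap E_{b_s})=\mu(O\cap E_c),\qquad \mu(O\cap E_{f_s})=\mu(O\cap E_{f_1}).
\]
Moreover, any two pairs of distinct curves from our family are equivalent under $\M(V)$. So the $2l$ sets $E_{b_s}$, $E_{f_s}$ have a common measure $\theta$, and their pairwise intersections have a common measure $\kappa$. In $L^2(\mu)$ this gives
\[
\Bigl\|\sum_{s=1}^l\bigl(\mathbf 1_{E_{b_s}}-\mathbf 1_{E_{f_s}}\bigr)\Bigr\|^2=2l(\theta-\kappa)\leq2l.
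\]
Taking the inner product with $\mathbf 1_O$, we obtain
\[
|\mu(O\cap E_c)-\mu(O\cap E_{f_1})|\leq\sqrt{2/l}<1/d.
\]
Therefore $px\in E_{f_1}$ for some $p\in\M(V')$, and $f=p^{-1}(f_1)$ satisfies \eqref{f} after an isotopy.

\textbf{Step 3:} the twists in $R_1$ and $R_2$ agree. The element $T_e^{-1}T_f$ fixes $x$, commutes with $T_{a_3}$ and sends $a_1$ to $a=T_f(a_1)$. Since $T_{a_1}x=T_{a_3}x$, it follows that
\[
T_ax=(T_e^{-1}T_f)T_{a_1}x=(T_e^{-1}T_f)T_{a_3}x=T_{a_3}x.
\]
In the same way $T_{a_1}^{-1}T_{a_3}$ fixes $x$, commutes with $T_e$ and sends $f$ to $T_{a_1}^{-1}(f)=a$. Since $T_fx=T_ex$, we get $T_ax=T_ex$. Hence $T_{a_3}x=T_ex$, and all admissible twists of $R_1$ and $R_2$ send $x$ to the same point.

\textbf{Step 4:} assembling $R$. Start with the good subsurface $P'$ and apply Lemma \ref{extend} to $f,a_1,a_2,a_3,a_4$ in turn. The resulting good subsurface contains $P$. Its framing is homotopic to $\xi$ on $P$, since the two give the same winding numbers on $P'$ and on $a_1,\dots,a_4$. So $(P,\xi)$ is good at $x$.

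Up to isotopy, $R$ is obtained from $P$ by attaching disjoint bands, each of which either lies in $R_1$ and has both ends on $P'$, or lies in $R_2$ and has both ends on $P''$. By (W), the core of each band can be closed up by a non-separating arc in $P'$ or $P''$ to an admissible curve of $R_1$ or $R_2$. By Step 3, Lemma \ref{extend} applies to these curves one after another. This shows that $R$ is good at $x$.
\end{proof}

\section{The cover attached to a point}\label{sec:cover}

Fix $0<\eta<1/10$ so small that
\begin{equation}\label{eta}
(\lfloor C\rfloor+1)^{1-3\eta}>C.
\end{equation}
Let $k=\lfloor\eta g\rfloor$ and let $\varepsilon$ be given by Proposition \ref{exist}. We assume that $g$ is large enough for that proposition, and for Proposition \ref{join} with $\lambda=\varepsilon/3$. We call a framed subsurface \emph{large} if it has one boundary component and genus at least $\varepsilon g$. The complement of a large subsurface is connected, and it is non-orientable if $F$ is.

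\subsection{Construction}
Let $(R,\xi)$ be large and let $b\subset R$ be a non-separating curve with a chosen side. We call $b$ \emph{neutral} if $\xi$ extends over the disc $D$ to a framing of $R_b$. If $b$ is oriented with the chosen side on its left, this says that its winding number takes one particular value, equal to $1$ or $-1$ according to convention. So neutral curves exist by (W), and $\M(R,\xi)$ is transitive on them.

For $x\in X$ let $L(x,b)$ be the largest normal subgroup of $\pi_1(UF_b)$ contained in
\[
\{\gamma\in\pi_1^+(UF_b):\Push(\gamma)x=x\}.
\]
It has finite index.

\begin{lem}\label{kills}
Let $R$ be large and good at $x$, and let $b\subset R$ be neutral. Then $L(x,b)$ contains $\xi(\ell)$ for every loop $\ell$ in $R_b$.
\end{lem}

\begin{proof}
Let $R'$ be obtained from $R_b$ by removing a collar of $\partial R$ that contains $D$. Then $R'$ is a deformation retract of $R_b$. It is also a subsurface of $R$, bounded by $b$ and by one more curve $\beta$. Let $F'$ be the closure of $F_b\setminus R'$, and let $Z$ be the orbit of $x$ under the pushes along loops of $\pi_1^+(UF')$. These pushes are supported outside $R'$, so $R'$ is good at every $z\in Z$.

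Let $\delta$ be an embedded arc in $F'$ from $D$ to a point $p\in\beta$, lifted to a path in $UF'$ from the base vector to $\xi(p)$. We claim that
\begin{equation}\label{fix}
\Push\bigl(\delta\,\xi(\ell)\,\delta^{-1}\bigr)z=z\qquad\text{for all } z\in Z\text{ and }\ell\in\pi_1(R',p).
\end{equation}

The group $\pi_1(R',p)$ is generated by non-separating simple loops. If we multiply such a loop by a suitable admissible simple loop lying on one side of it or the other, we get a non-separating simple loop whose winding number is larger or smaller by one. Such admissible loops exist by (W). Hence $\pi_1(R',p)$ is generated by admissible simple loops, and it suffices to prove \eqref{fix} when $\ell=c$ is one of them.

Choose a separating curve in $R'\setminus c$ which divides $R'$ into two subsurfaces of genus at least $\varepsilon g/3$, one containing $b$ and the other containing $\beta$ and $c$. After shrinking them slightly we get disjoint subsurfaces, both good at $z$. The arc $\delta$ leaves the first one at $b$, on the chosen side, and ends on the second. By Proposition \ref{join}, their union with a band along $\delta$ is good at $z$. This union contains $c$ and the band sum $c'$ of $c$ and $b$ along $\delta$. Since $b$ is neutral, the framing extends over the annulus bounded by $c$ and $c'$ in $F_b$, so $c'$ is admissible. Hence $T_cz=T_{c'}z$. As $\xi(c)$ is the tangent lift of the core of this annulus, (P1) gives \eqref{fix}.

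Take one arc $\delta$ if $F$ is orientable, and otherwise two arcs that differ by an orientation-reversing loop. By van Kampen's theorem, applied in the orientation double cover in the second case, the loops in \eqref{fix} and $\pi_1^+(UF')$ together generate $\pi_1^+(UF_b)$. So $Z$ is an orbit of $\pi_1^+(UF_b)$. The loops in \eqref{fix} act trivially on $Z$, and so do their conjugates in $\pi_1^+(UF_b)$. By the choice of the arcs, these include all conjugates of $\xi(\ell)$ in $\pi_1(UF_b)$.
\end{proof}

Let $R^c$ be the closure of $F\setminus R$. Over $R$ and over $R_b$ the unit tangent bundle is a product, so van Kampen's theorem gives identifications
\[
\frac{\pi_1(UF)}{\langle\!\langle\xi(\pi_1R)\rangle\!\rangle}\;=\;\frac{\pi_1(UR^c)}{\langle\!\langle\xi(\partial R)\rangle\!\rangle}\;=\;\frac{\pi_1(UF_b)}{\langle\!\langle\xi(\pi_1R_b)\rangle\!\rangle}.
\]
By Lemma \ref{kills} there is therefore a unique normal subgroup $K(x,R,b)$ of $\pi_1(UF)$ which contains $\xi(\pi_1R)$ and has the same preimage in $\pi_1(UR^c)$ as $L(x,b)$. It has finite index and lies in $\pi_1^+(UF)$. For $\phi\in\M(F)$ we have
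\begin{equation}\label{natural}
\phi K(x,R,b)=K(\phi x,\phi(R),\phi(b)).
\end{equation}

\begin{prop}\label{cover}
There are normal subgroups $K_x$ of finite index in $\pi_1(UF)$, one for each $x\in X$, which lie in $\pi_1^+(UF)$ and have the following properties.
\begin{enumerate}[(a)]
\item $K_{\phi x}=\phi K_x$ for all $\phi\in\M(F)$.
\item Every copy of $S_k^1$ in $F$ contains a large subsurface $(R,\xi)$ with $\xi(\pi_1R)\subseteq K_x$.
\item The point $T_cx$ is the same for all non-separating two-sided curves $c$ that lift to $K_x$. For $F=N_g$ it does not depend on the direction of the twist either.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $x$. We first show that $K(x,R,b)$ does not depend on $b$. Given another neutral curve $b'$, choose $\phi\in\M(R,\xi)$ with $\phi(b)=b'$. After composing $\phi$ with a power of an admissible twist disjoint from $b$, we may assume that $\phi x=x$. The class $\phi$ preserves $\xi$ and is the identity on $R^c$, so it acts trivially on $\pi_1(UF)/\langle\!\langle\xi(\pi_1R)\rangle\!\rangle$. By \eqref{natural} we get $K(x,R,b')=K(x,R,b)$. We denote this group by $K(x,R)$.

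Next let $R\subset\hat R$ be large and good at $x$, with the same framing, and let $b\subset R$ be neutral. By Lemma \ref{kills} for $\hat R$, the group $L(x,b)$ contains the lifts by $\xi$ of the loops in $\hat R\setminus R$. Hence so does $K(x,R)$, which therefore contains $\xi(\pi_1\hat R)$. By uniqueness, $K(x,R)=K(x,\hat R)$.

Now let $R$ and $R'$ be disjoint, large and good at $x$. By Proposition \ref{join} they lie in a common large good subsurface. So $K(x,R)=K(x,R')$, and $T_ex=T_{e'}x$ for admissible $e\subset R$ and $e'\subset R'$. If $F=N_g$, we can choose the band so as to reverse the orientation of one of the two subsurfaces relative to the other. In that case we also get $T_ex=T_{e'}^{-1}x$, so the direction of the twists does not matter.

By Proposition \ref{exist}, every copy of $S_k^1$ contains a large subsurface that is good at $x$. By Lemma \ref{connected} and the previous paragraph, all large good subsurfaces lying in copies of $S_k^1$ give the same group $K(x,R)$ and the same point $T_ex$. We call them $K_x$ and $x'$. Then (b) holds by construction, and (a) follows from \eqref{natural}.

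To prove (c), let $c$ be a non-separating two-sided curve that lifts to $K_x$. Its complement contains a copy of $S_k^1$, and in it a large subsurface $R$ which is good at $x$. Let $b\subset R$ be neutral. Then $\tilde c\in L(x,b)$. By (W) there are admissible curves $d,e\subset R$ such that $d$ meets $b$ once, $e$ misses $b\cup d$, and $R\setminus(b\cup d\cup e)$ is connected. Join the chosen side of $b$ to $c$ by an arc $\delta$ missing $d$ and $e$, and let $c'$ be the band sum of $c$ and $b$ along $\delta$. We orient a neighbourhood of $R\cup\delta\cup c$, in either way if $F=N_g$.

By (P1), the element $v=T_c^{-1}T_{c'}$ fixes $x$. It commutes with $T_e$, and since $c'$ meets $d$ once, $v(d)=T_{c'}(d)=T_d^{-1}(c')$. Therefore
\[
T_d^{-1}T_{c'}T_dx=vT_dv^{-1}x=vT_ex=T_ex.
\]
Using $T_dx=T_ex$ and the fact that $T_e$ commutes with $T_d$ and $T_{c'}$, we get $T_{c'}x=T_ex$. Hence $T_cx=T_{c'}x=x'$.
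\end{proof}

\subsection{The degree}

\begin{prop}\label{degree}
For large $g$, the index of $K_x$ in $\pi_1^+(UF)$ is at most $C$ if $F=N_g$ and at most $\sqrt C$ if $F=S_g$.
\end{prop}

\begin{proof}
Let $V_0$ be the complement of an open disc in $F$, and take the base vector over $\partial V_0$. Let $\rho\colon\pi_1(UF)\to G=\pi_1(UF)/K_x$ be the quotient map and let $q$ be the index in question. So $q$ is the order of $G^+=\rho(\pi_1^+(UF))$, and $|G|\leq2q$. Let $\mathcal R$ be the orbit of $\rho$ under $\M(V_0)$. By Proposition \ref{cover}(a), the kernel of each element of $\mathcal R$ is $K_y$ for some $y\in X$. We say that an element of $\mathcal R$ is \emph{onto on} a subsurface $V$ containing the base point if it maps $\pi_1(UV)$ onto $G$. It then maps $\pi_1^+(UV)$ onto $G^+$.

We first bound $q$ by a constant. Let $R\subset V_0$ be large with $\xi(\pi_1R)\subseteq K_x$. Then $\rho$ is onto on $V_0\setminus R$. By (W), $R$ contains $m=\lfloor\varepsilon g/2\rfloor$ disjoint neutral curves $b_1,\dots,b_m$ with connected complement. Let $t_i$ be a loop that crosses $b_i$ once and misses the other $b_j$. By (P2), pushes multiply the values $\rho(t_1),\dots,\rho(t_m)$ by arbitrary elements of $G^+$, without changing $\rho$ on $V_0\setminus R$. This gives $q^m$ elements of $\mathcal R$. Their kernels are distinct, because they agree on a subgroup that maps onto $G$. Hence $q^m\leq C^g$. So $|G|$ and $|\Aut(G)|$ are bounded in terms of $C$.

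Now write $V_0$ as a boundary connected sum, at the base point, of $h$ one-holed tori and, if $F=N_g$, one or two M\"obius bands. Here $h=g$ for $S_g$ and $h=\lfloor(g-1)/2\rfloor$ for $N_g$. Let $V_i$ be the sum of all the summands except the first $i$ tori. We claim that for $i\leq h-k$ there are $q^{2i}$ elements of $\mathcal R$ which are onto on $V_i$ and have distinct restrictions to the first $i$ tori.

Suppose that $i<h-k$ and that $\rho'\in\mathcal R$ is onto on $V_i$. By Proposition \ref{cover}(b) we can write $V_i$ as a boundary connected sum of a large subsurface $R$ with $\xi(\pi_1R)\subseteq\ker\rho'$ and a subsurface $V'$. Then $\rho'$ is onto on $V'$. Choose disjoint neutral curves $b_1,b_2\subset R$ with connected complement. Choose based simple loops $t_1,t_2$ spanning a one-holed torus in $R$, so that $t_j$ crosses $b_j$ once and misses the other curve. By (P2), pushes supported in $V_i$ give $q^2$ homomorphisms which differ on this torus and agree with $\rho'$ on $V'$. We compose them with an element of $\M(V_i)$ carrying the $(i+1)$-st standard torus to this one. The resulting $q^2$ elements of $\mathcal R$ agree with $\rho'$ on the first $i$ tori, differ on the next one, and are onto on $V_{i+1}$. The claim follows by induction.

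At most $|\Aut(G)|$ elements of $\mathcal R$ have the same kernel, so $q^{2(h-k)}\leq|\Aut(G)|\,C^g$. Put $n=q$ for $N_g$ and $n=q^2$ for $S_g$. In both cases
\[
n^{(1-2\eta)g-2}\leq|\Aut(G)|\,C^g.
\]
If $n>C$, then $n^{1-3\eta}>C$ by \eqref{eta}, and so $n^{\eta g-2}\leq|\Aut(G)|$. This is impossible for large $g$.
\end{proof}

\section{Maximal subgroups}\label{sec:max}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X=\M(F)/H$, let $x$ be the trivial coset and put $K=K_x$. Part (2) is Proposition \ref{degree}, and $H\subseteq\M(F,K)$ by Proposition \ref{cover}(a).

For every $y$ in the orbit $\M(F,K)x$ we have $K_y=K$. By Proposition \ref{cover}(c), all the generators of $\T(F,K)$ induce the same permutation of this orbit. Hence the commutator subgroup of $\T(F,K)$ fixes $x$, which proves (1).

Suppose that $\M(F,K)=\M(F)$. Then the orbit above is all of $X$. By Proposition \ref{cover}(b) and (W), there are two curves $c$, $d$ which meet once and lift to $K$. The element $T_c^{-1}T_d$ acts trivially on $X$, and so $H$ contains its normal closure. By Lemma \ref{pair} this is $\T(F)$, which proves (3).
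\end{proof}

It remains to check that the groups $\M(F,K)$ are congruence subgroups. This is probably known to experts, and we include a proof for completeness.

\begin{lem}\label{congruence}
Let $g\geq7$, and let $K\subseteq\pi_1^+(UF)$ be a normal subgroup of finite index in $\pi_1(UF)$. Then $\M(F,K)$ is a congruence subgroup.
\end{lem}

\begin{proof}
Let $\pi$ be the image of $K$ in $\pi_1(F)$ and let $\Sigma\to F$ be the corresponding cover. The surface $\Sigma$ is closed and orientable, of genus at least $3$. The group $\pi_1(U\Sigma)/K$ is generated by the fibre, so it is cyclic, of order $r$ say. Let $\Psi\subseteq\M(\Sigma)$ be the kernel of the action on $H_1(U\Sigma;\Z_r)$. It has finite index, preserves $K$, and contains all separating twists and the $r$-th powers of all twists.

Let $\pi_j$ denote the lower central series of $\pi$, and let $\mathcal I$ be the Torelli group of $\Sigma$. The Johnson homomorphism $\tau$ maps $\mathcal I$ to the finitely generated abelian group
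\[
\mathcal A=\mathrm{Hom}(\pi/\pi_2,\pi_2/\pi_3)/(\pi/\pi_2),
\]
and its kernel is generated by separating twists \cite{Jo}. Hence $\tau^{-1}(n\mathcal A)\subseteq\Psi$ for some $n\geq1$. Put $M=4nr$, and let $\Lambda_0$ be the subgroup of $\pi$ generated by $\pi_3$ and all $M$-th powers. It has finite index. Modulo $\pi_3$ we have $a^Mb^M=(ab)^M[a,b]^{\pm\binom M2}$, and $\pi/\pi_2$ is torsion-free. It follows that every element of $(\Lambda_0\cap\pi_2)/\pi_3$ is divisible by $M/2$ in $\pi_2/\pi_3$.

Suppose that $\psi\in\M(\Sigma)$ is trivial in $\Out(\pi/\Lambda_0)$. Then it acts trivially on $H_1(\Sigma;\Z_M)$. By Mennicke's theorem \cite{Me}, the level $M$ subgroup of the symplectic group is generated by $M$-th powers of transvections. So $\psi=\psi_1\psi_2$, where $\psi_1\in\mathcal I$ and $\psi_2$ is a product of $M$-th powers of twists. The factor $\psi_2$ lies in $\Psi$ and is trivial in $\Out(\pi/\Lambda_0)$. Thus $\psi_1$ is trivial there too, and $\tau(\psi_1)\in(M/2)\mathcal A\subseteq n\mathcal A$. We conclude that $\psi\in\Psi$.

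Finally, let $\Lambda\subseteq\Lambda_0$ be a characteristic subgroup of finite index in $\pi_1(F)$, and let $\phi\in\M(F)$ be trivial in $\Out(\pi_1(F)/\Lambda)$. Then $\phi$ has a lift to $\Sigma$ which acts trivially on $\pi/\Lambda_0$. This lift preserves orientation, since it acts trivially on $H_1(\Sigma;\Z_M)$ and $M>2$. So it lies in $\Psi$, and $\phi$ preserves $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maximal}]
Let $H$ be maximal, of index at most $C^g$. If $H$ contains $\T(F)$, then $F=N_g$ and $H=\T(N_g)$. This group is the kernel of the determinant of the action on $H_1(N_g;\mathbb R)$ (see \cite[Theorem 2.4]{Le}). The same sign is the determinant of the action on $H_1(N_g;\Z_3)$, so $H$ is a congruence subgroup. Otherwise Theorem \ref{main} gives $H\subseteq\M(F,K)\neq\M(F)$. Hence $H=\M(F,K)$, and Lemma \ref{congruence} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{simple}]
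A proper subgroup of index at most $C^g$ lies in a maximal one. By Theorem \ref{maximal} the latter is a proper congruence subgroup, which proves the first statement. For the second, take a maximal subgroup of index at most $C^g$ in the simple quotient. Its preimage in $\M(F)$ is a congruence subgroup, and the normal core of this preimage is the kernel of the quotient map.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gaps}]
Let $\lambda$ be the limit. We may assume that $\lambda>1$, so that $H_g\neq\T(N_g)$ for large $g$. Let $C>\lambda$. By Theorem \ref{maximal} and Remark \ref{converse}, for large $g$ the index of $H_g$ is at most $n^{g+1}$, where $n\leq C$ is an integer (respectively a perfect square). So the interval $[\lambda,C]$ contains an integer (respectively a perfect square). Letting $C$ decrease to $\lambda$ proves the first statement.

For $F=S_g$ and $C=8$ the group $K$ has index $2$. It is therefore the kernel of a non-zero class in $H^1(US_g;\Z_2)$. Such a class is a spin structure if it is non-zero on the fibre, and comes from $H^1(S_g;\Z_2)$ otherwise.
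\end{proof}

\end{document}
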